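# Optimal individual fairness for planar decompositions in polynomial time

Claude

*Autonomous unpublished manuscript*

**Abstract.** We give a polynomial-time randomized decomposition of a planar graph into connected clusters of induced diameter at most $R$ that separates every pair $u,v$ with probability $\Theta(\min\{1,d(u,v)/R\})$. It also meets the compression requirement of Munagala and Sankar, so none of their trade-offs is necessary. The recent planar $L_1$ embedding theorem implies that such a distribution exists. To compute it, we give a deterministic polynomial-time 10-approximation for sparsest cut with arbitrary demands in planar graphs. This approximation does not use the embedding theorem.

## 1. Introduction

Let $G=(V,E)$ be a connected unweighted planar graph with $n$ vertices, metric $d$ and diameter $D$. For an integer $R\ge1$, put $\rho_{uv}=d(u,v)/R$.

Klein, Plotkin and Rao [KPR] randomly partition $G$ into clusters of diameter $O(R)$, separating $u,v$ with probability $O(\rho_{uv})$. Munagala and Sankar [MS] ask for a matching lower bound, which they call *individual fairness*. They also ask for connected clusters (CON) and for compression (COMP). Compression means $O(n/R)$ clusters in expectation and, when $R\le D$, always $\Omega(D/R)$ clusters of diameter $\Omega(R)$.

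### Previous results

All rows below have upper bound $O(\rho)$ and run in polynomial time.

| Source | CON | COMP | Lower bound for $\rho\le1$ |
|---|---|---|---|
| [MS] | yes | yes | $\Omega(\epsilon^2\rho^{2+\epsilon})$ |
| [MS] | yes | no | $\Omega(\epsilon\rho^{1+\epsilon})$ or $\Omega(\rho/\log R)$ |
| [MS] | no | no | $\Omega(\rho/\sqrt{\log R})$ |
| **This paper** | **yes** | **yes** | $\Omega(\rho)$ |

Munagala and Sankar showed that the bound $\Omega(\rho)$ would imply the planar $L_1$ embedding conjecture. OpenAI [OAI] proved that conjecture in September 2026. Their theorem is an existence statement, and I know of no polynomial-time version of it.

By LP duality, computing such an embedding reduces to *sparsest cut with general demands*. Given nonnegative edge capacities and nonnegative demands on vertex pairs, this problem asks for a cut minimizing the ratio of its capacity to the demand it separates.

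For planar graphs, the best previous polynomial-time ratio I know is Rao's $O(\sqrt{\log n})$ [Rao]. Cohen-Addad, Gupta, Klein and Li [CGKL] obtain $2+\epsilon$ in quasipolynomial time. Le [Le] recently embedded planar metrics into graphs of treewidth $O(\log n)$, but the known constant-factor algorithms [GTW, CKM+, CMV] take superpolynomial time at that treewidth.

Thus known results, together with the short argument in Section 7, give optimal fairness in quasipolynomial time. The main work of this paper is to reach polynomial time.

### New results

**Theorem 1.** There are absolute constants $c,C>0$ and a randomized polynomial-time algorithm that, given $G$ and $R$, outputs a partition with the following properties.

1. Every cluster induces a connected subgraph of diameter at most $R$.
2. For all $u,v$,
$$c\min\{1,\rho_{uv}\}\le\Pr[u,v\text{ are separated}]\le C\min\{1,\rho_{uv}\}.$$
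3. The expected number of clusters is at most $1+Cn/R$. If $R\le D$, every outcome has at least $D/(4R)$ clusters that contain two vertices at distance at least $\lfloor R/4\rfloor$.

**Theorem 2.** Sparsest cut with general demands in planar graphs has a deterministic polynomial-time 10-approximation.

A *cut measure* is a family of weights $\nu_S\ge0$ for $S\subseteq V$. Write $\nu(u,v)$ for the total weight of the sets separating $u$ and $v$. These functions are exactly the $L_1$ pseudometrics on $V$.

**Theorem 3.** Let a connected planar graph have positive rational edge lengths $\ell$, and let $t(u,v)\ge0$ be rational targets on pairs, not all zero. Let $\theta^*$ be the largest $\theta$ for which some cut measure satisfies
$$\nu(u,v)\le\ell(uv)\text{ on edges},\qquad \nu(u,v)\ge\theta\,t(u,v)\text{ on all pairs}.$$
In deterministic polynomial time one can find such a measure with $\theta\ge\theta^*/20$.

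Taking $t$ to be the graph metric gives an $\ell_1$ embedding whose distortion is within a factor 20 of the optimum. By [OAI], that distortion is constant.

In the three theorems, [OAI] is used only for the lower bound in Theorem 1(2). Without it, the algorithm is still provably within a constant factor of the best fairness attainable on each input (Proposition 12).

### Approach and credits

We reduce sparsest cut to finding one quasi-geodesic path in the dual graph. We split this path recursively, to depth $O(\log n)$, into pieces that lie in *corridors* and affect disjoint sets of faces. Given two vertices associated with a branch of the recursion, every corridor on the branch can be described with $O((\log\log n)^3)$ bits. A linear program that remembers $O(\sqrt{\log n})$ corridors per branch then has polynomial size, and it can be rounded with loss 9.

The use of an LP over decompositions of a dual cycle follows [CGKL]. Top-down rounding and its analysis by flows come from [CKR]; see also [GTW]. Remembering only checkpoints and the current block comes from [CKM+]. Portals on shortest-path separators are as in [Tho]. The shortcutting in Lemma 5 resembles the curve surgery of [HS], and the hashing is in the spirit of color-coding [AYZ].

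### Results used

All constants below are absolute. The objects in (F1)–(F3) can be computed or sampled in polynomial time.

**(F1)** [LT, Tho] Given a connected planar graph with nonnegative vertex weights and a rooted spanning tree, there are at most three root paths whose removal leaves components with at most $2/3$ of the total weight each.

**(F2)** [BLT] For every $r\ge1$, a planar graph has a family of vertex sets of diameter at most $\beta_0r$ such that every ball of radius $r$ lies in one of them, and every vertex lies in at most $\tau$ of them.

**(F3)** [AGG+, Fil] For every $\Delta\ge1$, an unweighted planar graph has a random partition into clusters of induced diameter at most $\Delta$ that cuts each edge with probability $O(1/\Delta)$.

**(F4)** [OAI, Theorem 1.1] Every connected planar graph with positive edge lengths has a cut measure with $d/C_0\le\nu\le d$.

Logarithms are base 2, and randomized algorithms may use coins of rational bias.

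## 2. Optimizing over a labeling grammar

Let $\Omega$ be a finite set with rational demands $w(u,v)\ge0$ on its pairs. The demand of a labeling $\varphi:\Omega\to\{0,1\}$ is the total demand of the pairs with different labels.

A *grammar* has finitely many states and rules. Each state $s$ has a *territory* $W_s\subseteq\Omega$, and the start state has territory $\Omega$. A rule at $s$ specifies:

- a nonnegative integer cost;
- at most two distinct child states, whose territories are disjoint subsets of $W_s$;
- labels for the remaining elements of $W_s$.

A *derivation* is a finite tree grown from the start state by applying a rule at every node. It labels each element of $\Omega$ exactly once. Its cost is the sum of its rule costs, and we assume this sum is always positive.

Suppose we are also given an integer $h\ge1$ and a collection of *lists*, each a set of at most $\Lambda$ states. A derivation is *tame* if it has depth at most $h$ and the states on each root-to-leaf path lie in a single list.

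**Lemma 4.** Given a budget $c^*$, suppose some tame derivation has cost at most $c^*$ and demand at least $w^*$. Then a derivation with demand-to-cost ratio at least $w^*/(9c^*)$ can be found deterministically, in time polynomial in the input size, $2^h$ and $\Lambda^{\sqrt h}$.

**Proof.** Put $k=\lceil\sqrt h\rceil$, and call depths divisible by $k$ *checkpoints*. For $0\le j\le h$ let
$$I_j=\{0\le i\le j:\ k\mid i\ \text{ or }\ i\ge k\lfloor j/k\rfloor\}.$$
A *record* of depth $j$ is a tuple $(s_i)_{i\in I_j}$ of states from one list. Its territory is $W_{s_j}$. Each list gives at most $(h+1)\Lambda^{2k+1}$ records.

Since $I_{j+1}\subseteq I_j\cup\{j+1\}$, a record and a rule at $s_j$ determine a tuple for each child. Call the record together with the rule a *move* if all these tuples are records. We consider only derivations built from moves, starting at the start state. These include all tame derivations.

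*The linear constraints.* Introduce a variable $y_m\ge0$ for each move. Put $y_r=1$ for the start record. For every other record $r$, let $y_r$ be the sum of $y_m$ over moves having $r$ as a child. Require
$$\sum_{m\text{ at }r}y_m=y_r\quad\text{for all }r,\qquad \sum_m\operatorname{cost}(m)\,y_m\le c^*.\tag{1}$$

Given a feasible $y$, grow a random derivation by independently choosing move $m$ with probability $y_m/y_r$ at every node with record $r$. By induction on depth, the expected number of occurrences of $m$ is $y_m$.

*A chain for each pair.* Fix $u\ne v$. In a derivation, the nodes whose territories contain $u$ form a path from the root. Define:

- $\xi_0=\varphi(u)$;
- $\xi_1$, the record of the first checkpoint node on this path whose territory omits $v$;
- $\xi_2$, the record of the first node on this path whose territory omits $v$.

If a required node does not exist, use the label $\varphi(u)$ in place of its record. Define $\xi_5,\xi_4,\xi_3$ in the same way with $u$ and $v$ exchanged.

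For each $i\in\{1,\dots,5\}$ there is a set $\mathcal M_i$ of moves such that every derivation uses exactly one move of $\mathcal M_i$, once, and that move determines $(\xi_{i-1},\xi_i)$:

- $\mathcal M_1$ consists of the moves that label $u$. Such a move stores all checkpoint states on its path, and hence all checkpoint records.
- $\mathcal M_2$ consists of the moves whose stored checkpoint territories all contain both $u$ and $v$, and which either label $u$ or create a checkpoint child containing $u$ but not $v$. Such a move determines $\xi_1$. It stores every state since the last checkpoint, so it also determines $\xi_2$.
- $\mathcal M_3$ consists of the moves whose territory contains both $u$ and $v$ while no child's territory does.
- $\mathcal M_4$ and $\mathcal M_5$ are symmetric to $\mathcal M_2$ and $\mathcal M_1$.

Form an undirected multigraph whose vertices are the records and the two labels $0,1$. For each $i$ and $m\in\mathcal M_i$, join the two items determined by $m$ with an edge of capacity $y_m$. Let $\Psi_{uv}(y)$ be the maximum flow from $0$ to $1$.

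Maximize $\sum w(u,v)\Psi_{uv}(y)$ subject to (1). After adding flow variables, this is a linear program of the required size.

The move counts of the assumed tame derivation satisfy (1). If that derivation separates $u,v$, then $\xi_0,\dots,\xi_5$ is a walk between the two labels, so $\Psi_{uv}\ge1$. Hence the LP optimum $\Psi^*$ is at least $w^*$.

*Rounding.* Let $\delta=\Pr[\varphi(u)\ne\varphi(v)]$ in the random derivation. Color each record whose territory contains $u$ but not $v$ by the more likely value of $\varphi(u)$ in a random expansion from that record. Color the records containing $v$ but not $u$ symmetrically. Give each label its own color, and color everything else arbitrarily.

Condition on $\xi_i=r$, where $i\in\{1,2\}$ and $r$ is a record. The expansion below that node uses fresh randomness and does not label $v$. Thus $\varphi(u)$ and $\varphi(v)$ are conditionally independent.

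If their conditional means are $a$ and $b$, the color of $r$ differs from $\varphi(u)$ with conditional probability
$$\min\{a,1-a\}\le a(1-b)+(1-a)b.$$
Averaging, the color of $\xi_i$ differs from $\varphi(u)$ with probability at most $\delta$. The same holds for $\xi_3,\xi_4$ and $\varphi(v)$.

The coloring is a cut between $0$ and $1$, so
$$\Psi_{uv}(y)\le\sum_{i=1}^5\Pr[\xi_{i-1},\xi_i\text{ differ in color}]\le\delta+2\delta+3\delta+2\delta+\delta=9\delta.$$
For optimal $y$ we therefore have
$$\mathbb E\Big[\text{demand}-\frac{\Psi^*}{9c^*}\,\text{cost}\Big]\ge0.$$

Finally, apply the method of conditional expectations to the fewer than $2^{h+1}$ choices. It needs, for each record, the expected cost below it, the means of its labels, and the separation probabilities of its pairs. All are computed by bottom-up recursion. ∎

## 3. Reduction to a quasi-geodesic

### Preprocessing

Take a planar sparsest cut instance with some positive demand. Add zero-capacity edges to make it connected, and let $m$ be the number of edges. An optimum of zero is detected from the components of the positive-capacity edges, so assume the optimum is positive.

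Guess the largest capacity $\mu$ in an optimal cut. Contract all edges of larger capacity and delete loops. Replace each remaining capacity $c_e$ by the integer $\ell_e=\lfloor100mc_e/\mu\rfloor+1$. After rescaling by $\mu/(100m)$, no cut becomes cheaper, and the optimal cut grows by a factor of at most $1.01$.

Take the planar dual and subdivide the dual of $e$ into $\ell_e(n+n_0)$ unit edges, where $n_0$ is a large constant. This gives a connected simple plane graph $H$ with $N=n^{O(1)}$ vertices. By the choice of $n_0$, we may assume that $N$ exceeds any required constant and
$$\operatorname{girth}(H)\ge\log^2N.$$
Through Section 6, distances and balls refer to $H$, and $\Omega$ is its set of faces.

We add edge sets over $\mathbb F_2$. In such sums, a walk stands for the edges it uses an odd number of times. For a walk, $|\cdot|$ denotes its length.

An edge set is *even* if all its degrees are even. By planar duality, the even sets are exactly the sets of edges across which some labeling of $\Omega$ changes. Write $\operatorname{dem}(Z)$ for the demand of such a labeling, and put
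$$\lambda=\max_{Z\ne\emptyset\text{ even}}\frac{\operatorname{dem}(Z)}{|Z|}>0.$$
For Theorem 2 it suffices to find an even set with ratio at least $\lambda/9.6$.

Demand is subadditive under addition of even sets. In particular,
$$\operatorname{dem}(Z')\ge\operatorname{dem}(Z)-\lambda|Z+Z'|.\tag{2}$$

Fix a shortest path for each ordered pair of vertices.

**Lemma 5.** There is a path $\alpha(0),\dots,\alpha(L)$ with $\frac12\log^2N\le L\le N$ such that
$$d(\alpha(s),\alpha(t))\ge|s-t|/100\quad\text{for all }s,t.\tag{3}$$
Moreover, the fixed shortest path $\pi$ between its ends satisfies
$$|\pi|\le0.02L,\qquad \operatorname{dem}(\alpha+\pi)\ge0.98\lambda L.$$

**Proof.** By subadditivity, some simple cycle $Z$ attains $\lambda$. Write it as a closed walk. While the walk has positive length, choose a shortest subwalk $\alpha_i$ of positive length whose ends are at distance at most $|\alpha_i|/50$. One exists because the whole walk qualifies. Replace it by the fixed shortest path $\pi_i$.

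Each step shortens the walk by at least $0.98|\alpha_i|$, and $Z=\sum_i(\alpha_i+\pi_i)$. Hence
$$\sum_i\operatorname{dem}(\alpha_i+\pi_i)\ge\lambda|Z|\ge0.98\lambda\sum_i|\alpha_i|.$$
Some $\alpha=\alpha_i$ therefore satisfies the demand bound. Its length $L$ is at most $|Z|\le N$. Since $\alpha+\pi\ne\emptyset$, the girth is at most $2L$.

Minimality gives (3), even with 50 in place of 100, for every proper subwalk. The two ends are then at distance at least $(L-1)/50-1\ge L/100$. ∎

The algorithm guesses $x_0=\alpha(0)$, $y_0=\alpha(L)$ and $L$, and so knows $\pi$. The path $\alpha$ itself appears only in the analysis.

## 4. Corridors and their grammar

Fix faces $F_0$ and $F_1$ incident with $x_0$ and $y_0$, respectively. For even $Z$, let $\chi_Z:\Omega\to\mathbb F_2$ be the labeling that vanishes at $F_0$ and changes exactly across $Z$. It is linear in $Z$.

If no edge of $Z$ touches a connected vertex set, then $\chi_Z$ is constant on the faces incident with that set.

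Fix a path of faces from $F_0$ to $F_1$. For any edge set $Z$, let $\operatorname{par}(Z)$ be the parity of the number of its edges that this path crosses. This function is linear, and $\operatorname{par}(Z)=\chi_Z(F_1)$ for even $Z$.

A *port* is a ball $A=\operatorname{Ball}(x,g)$ with a specified center $x$, a specified radius $g\in\{2,4,8,\dots\}$, and a fixed breadth-first spanning tree $T_A$.

A *corridor* is a triple $(A,U,B)$ of pairwise disjoint vertex sets such that:

- $A$ and $B$ are ports, with centers $x$ and $y$;
- $U$ is connected and adjacent to both ports;
- some $x_0$–$x$ path avoids $U\cup B$, and some $y_0$–$y$ path avoids $U\cup A$.

Associate four objects with a corridor.

- The *inner edge set* $K$ consists of $T_A\cup T_B$ and all edges of $H[A\cup U\cup B]$ with an end in $U$.
- The set $\mathrm{Ext}$ is the union of the components of $H-(A\cup U\cup B)$ that contain $x_0$ or $y_0$.
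- The *outer edge set* $O$ consists of $T_A\cup T_B$ and all edges with an end in $\mathrm{Ext}$ and no end in $U$.
- The *territory* $W$ is the union of the supports of $\chi_Z$ over all even $Z\subseteq K$ with $\operatorname{par}(Z)=0$. It can be computed from a basis of this vector space.

A *completion* is a set $\omega\subseteq O$ such that $\gamma+\omega+\pi$ is even for $x$–$y$ walks $\gamma$. One always exists. Follow the $x_0$–$x$ path in the definition until it first reaches $A$, and continue in $T_A$ to $x$. Do the same from $y_0$, and add the two paths. Fix one completion for each corridor.

**Lemma 6.** Let $Z'\subseteq O$ be even. Then $\chi_{Z'}$ has a single value $\eta$ on the faces incident with $U$, and $\chi_{Z'}=\eta$ throughout $W$.

**Proof.** The first assertion holds because $U$ is connected and $Z'$ does not touch it.

Let $Z\subseteq K$ be even with $\operatorname{par}(Z)=0$. No edge of $Z$ touches $\mathrm{Ext}$, and $\chi_Z(F_0)=\chi_Z(F_1)=0$. So $\chi_Z$ vanishes on every face incident with $\mathrm{Ext}$.

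Consider the pointwise product $\psi=\chi_Z(\chi_{Z'}+\eta)$ and an edge $e\notin T_A\cup T_B$.

- If $e\in Z$, it touches $U$, so the second factor vanishes on both sides of $e$.
- If $e\in Z'$, it touches $\mathrm{Ext}$, so the first factor vanishes on both sides.
- Otherwise, neither factor changes across $e$.

Thus $\psi$ changes only across an even subset of the forest $T_A\cup T_B$, and such a subset is empty. Hence $\psi\equiv\psi(F_0)=0$. So $\chi_{Z'}=\eta$ on the support of $\chi_Z$. ∎

A *split* of a corridor $(A,U,B)$ consists of pairwise disjoint connected sets $U_1,Q,U_2\subseteq U$, where $Q$ is a port, $U_1$ is adjacent to $A$ and $Q$, and $U_2$ is adjacent to $Q$ and $B$.

**Lemma 7.** For a split, $(A,U_1,Q)$ and $(Q,U_2,B)$ are corridors. Their associated objects satisfy:

1. $K_1,K_2\subseteq K$;
2. $O\cup K_2\subseteq O_1$ and $O\cup K_1\subseteq O_2$;
3. $W_1$ and $W_2$ are disjoint subsets of $W$.

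**Proof.** The given $x_0$–$x$ path avoids $U_1\cup Q$. The given $y_0$–$y$ path extends through $B$, $U_2$ and $Q$ to the center of $Q$, avoiding $U_1\cup A$. So the first triple is a corridor, and the second is symmetric. Statement 1 is immediate and gives $W_1,W_2\subseteq W$.

The $y_0$–$y$ path also shows that $\mathrm{Ext}\cup B\cup U_2\subseteq\mathrm{Ext}_1$. Every edge of $O\cup K_2$ outside $T_A\cup T_Q$ has an end in $\mathrm{Ext}\cup B\cup U_2$ and no end in $U_1$. Together with symmetry, this proves statement 2.

Finally, let $Z\subseteq K_2$ be even with $\operatorname{par}(Z)=0$. Since $U_1\subseteq\mathrm{Ext}_2$, the labeling $\chi_Z$ vanishes on the faces incident with $U_1$, as in the preceding proof. Since $Z\subseteq O_1$, Lemma 6 shows that it vanishes on $W_1$. Hence $W_1\cap W_2=\emptyset$. ∎

### States and rules

Apart from the start state, a state $s$ is a corridor together with two bits $\sigma_s,\eta_s$. We require that $K$ contain an $x$–$y$ walk with $\operatorname{par}=\sigma_s$. Let $\gamma_s$ be a shortest such walk, found by breadth-first search on vertex–parity pairs.

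The territory $W_s$ is that of the corridor. Using the corridor's fixed completion $\omega$, define the reference labeling
$$f_s=\chi_{\gamma_s+\omega+\pi}+\eta_s\quad\text{on }W_s.$$

There are three kinds of rules.

- **Stop.** Label $W_s$ by $f_s$, at cost $|\gamma_s|\ge1$.
- **Split.** Choose children $s_1,s_2$ whose corridors arise from a split, with $\sigma_{s_1}+\sigma_{s_2}=\sigma_s$. Put $f'=f_s+\chi_{\gamma_s+\gamma_{s_1}+\gamma_{s_2}}$. The rule is allowed if $f_{s_i}=f'$ on $W_{s_i}$ for both $i$. It labels the rest of $W_s$ by $f'$, at cost zero.
- **Start.** At the start state, choose one child $s$ with port centers $x_0,y_0$ and with $f_s=\chi_{\gamma_s+\pi}$ on $W_s$. Label $\Omega\setminus W_s$ by $\chi_{\gamma_s+\pi}$, at cost $|\pi|$.

By Lemma 7, this is a grammar.

**Lemma 8.**

(a) A derivation produces the labeling $\chi_{\Gamma+\pi}$, where $\Gamma$ is the sum of the walks $\gamma_s$ at its leaves. Its cost is at least $|\Gamma+\pi|$.

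(b) In the Split and Start rules, the conditions on the children's reference labelings can always be met by choosing their bits $\eta$.

**Proof.** (a) We claim that a derivation below $s$ labels $W_s$ by $f_s+\chi_{\gamma_s+\Gamma_s}$, where $\Gamma_s$ is the concatenation of its leaf walks. Note that $\Gamma_s$ is an $x$–$y$ walk in $K$ of parity $\sigma_s$. So $\chi_{\gamma_s+\Gamma_s}$ is supported in $W_s$.

The claim is clear for Stop. For Split, the children's territories are disjoint, so by induction the labeling of $W_s$ is
$$f'+\chi_{\gamma_{s_1}+\Gamma_{s_1}}+\chi_{\gamma_{s_2}+\Gamma_{s_2}}=f_s+\chi_{\gamma_s+\Gamma_s}.$$
The Start rule then gives $\chi_{\gamma_s+\pi}+\chi_{\gamma_s+\Gamma}=\chi_{\Gamma+\pi}$ on all faces. The cost bound is immediate.

(b) We have $f'=\chi_{\gamma_{s_1}+(\omega+\gamma_{s_2})+\pi}+\eta_s$. By Lemma 7, $\omega+\gamma_{s_2}$ is a completion of the first child. It differs from that child's fixed completion by an even subset of $O_1$. By Lemma 6, the two resulting labelings differ by a constant on $W_{s_1}$, which $\eta_{s_1}$ absorbs.

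The second child is symmetric. For Start, use the same argument with the empty completion. ∎

## 5. Short lists of states

The full grammar is too large. We now select polynomially many states and arrange them in short lists.

### Regions

Fix a breadth-first spanning tree of $H$, and start with the region $V(H)$. For a region $Y$, apply (F1) to $H$ with weight one on $Y$ and zero elsewhere. This gives a union $S_Y$ of at most three shortest paths. The children of $Y$ are its nonempty intersections with the components of $H-S_Y$.

The resulting tree has depth $O(\log N)$, and siblings are disjoint. If $Y$ is the deepest region containing a given nonempty connected set, then that set meets $S_Y$.

### Nested partitions

Put $\beta=\max\{4,\lceil3\beta_0\rceil\}$ and $j_{\max}=\lceil\log_\beta N\rceil$. We construct partitions $\mathcal P_j$ of $V(H)$, for integers $j\le j_{\max}$, such that:

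- $\mathcal P_{j-1}$ refines $\mathcal P_j$;
- parts of $\mathcal P_j$ have diameter at most $\beta^{j+1}$;
- every ball of radius $2\beta^j$ meets at most $\tau$ parts of $\mathcal P_j$.

For $j<0$, use singletons. For $j\ge0$, take the cover (F2) with $r=3\beta^j$. Choose a vertex $v_P$ in each $P\in\mathcal P_{j-1}$, and assign $P$ to a cover set containing $\operatorname{Ball}(v_P,3\beta^j)$. Merge the parts assigned to the same set.

That set contains each of its assigned parts, which gives the diameter bound. If $\operatorname{Ball}(v,2\beta^j)$ meets $P$, then $v$ lies in the set assigned to $P$. This gives the third property.

### Parameters and cylinders

Set
$$\kappa=\frac1{200\beta^2},\qquad M=\frac2\kappa\ge6400,\qquad \varepsilon=\frac{\varepsilon_0}{\lceil\log N\rceil},$$
where the constant $0<\varepsilon_0<1/M$ is chosen in Lemma 11. For $\ell>0$, let $g(\ell)$ be the power of two in $(\varepsilon\ell/2,\varepsilon\ell]$.

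The *root ports* have centers $x_0,y_0$ and radius $g(L)$. This radius is at least 2 because $L\ge\frac12\log^2N\ge2/\varepsilon$.

The algorithm also guesses a prime $p\le\log^7N$. Number the parts of each $\mathcal P_i$ by distinct integers in $[1,N]$. The *level-$i$ residue* of $v$ is the number of its part modulo $p$.

The *cylinder* $\operatorname{Cyl}_j(v)$ consists of the vertices whose residues agree with those of $v$ at every level from $j$ to $j_{\max}$. It depends only on the part of $\mathcal P_j$ containing $v$, and it grows with $j$.

### The lists

Let $\operatorname{Ports}(v)$ contain the root ports and the ports obtained as follows. Take a region $Y\ni v$, one of the paths of $S_Y$, and a power of two $g$ with $2\le g\le N$. Mark every $(g/2)$-th vertex of the path, starting at its first vertex. Include $\operatorname{Ball}(q,g)$ for each marked $q$ with $d(q,v)\le3g/\varepsilon$.

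Since the path is shortest, only $O(1/\varepsilon)$ marked vertices qualify. Hence $|\operatorname{Ports}(v)|=O(\log^3N)$.

Let $k=\lceil C_1\log\log N\rceil$ for a sufficiently large constant $C_1$. For a vertex $v'$ and $0\le j^*\le j_{\max}$, consider the cylinders
$$\operatorname{Cyl}_j(u),\qquad j^*-k\le j\le j^*,\quad u\in\operatorname{Ball}(v',2\beta^{j^*}).\tag{4}$$
There are at most $\tau(k+1)p^k$ of them, because the residues from level $j^*$ upward have at most $\tau$ possibilities. Let $\mathcal X(v')$ consist of all unions of at most $k$ such cylinders with a common $j^*$. Then
$$|\mathcal X(v')|\le2^{O((\log\log N)^3)}.$$

For each pair $(v,v')$, form a list containing the start state and every state whose corridor $(A,U,B)$ satisfies:

- $A,B\in\operatorname{Ports}(v)$;
- for some $X\in\mathcal X(v')$, the set $U$ is the component of $H[X\setminus(A\cup B)]$ containing $v'$.

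There are $N^2$ lists, each of size at most
$$\Lambda=2^{O((\log\log N)^3)}.\tag{5}$$
Restrict the grammar to the states in these lists. The lists and all remaining rules can be constructed in polynomial time.

## 6. A near-optimal tame derivation

### 6.1 Splitting the path

We build a binary tree of integer intervals $J=[a,b]$, starting from $[0,L]$. Write $|J|=b-a$. Every endpoint $a$ carries a port with center $q_a$ and radius $g_a$ such that
$$d(q_a,\alpha(a))\le g_a/2.\tag{6}$$
Times $0$ and $L$ carry the root ports.

The *core* of $J$ is
$$\{t\in\mathbb Z:\ a+Mg_a<t<b-Mg_b\}.$$
Make $J$ a leaf if its core is empty or if it is *short*, meaning $|J|<2/\varepsilon$.

Otherwise, let $Y$ be the deepest region containing the image of the core under $\alpha$. Call a core time $t$ a *hit* if $\alpha(t)\in S_Y$. A hit exists because this image is connected. Choose a hit $z$ nearest to the midpoint of the core.

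Put $g_z=g(|J|)\ge2$. On a path of $S_Y$ through $\alpha(z)$, choose a vertex $q_z$ that is marked for radius $g_z$ and satisfies (6). The children of $J$ are $[a,z]$ and $[z,b]$.

Their cores lie in the core of $J$, on opposite sides of $z$. Monotonicity of $g(\cdot)$ and induction give
$$\varepsilon|J|/2<g_a,g_b<|J|/M,\qquad g_z\le\min\{g_a,g_b\}.\tag{7}$$

**Lemma 9.** The tree has at most $h=O(\log N)$ levels, with a constant independent of $\varepsilon_0$.

**Proof.** Let $I\supseteq I'\supseteq I''$ be nonempty cores at three consecutive nodes. It suffices to show that $I''$ has a deeper region than $I$ or at most half its length. Suppose all three have the same region.

Write $I=[l,r]$, with midpoint $m$ and chosen hit $z$. By symmetry, assume $I'=[l',r]$ with $l'>z$. If $l'\ge m$, we are done. Otherwise there is no hit in $[l',m]$, so the hit $z'$ chosen in $I'$ exceeds $m$. If $I''$ lies to the right of $z'$, we are again done.

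In the remaining case, $I''$ contains a hit $t$ with $m<t<z'$. The choice of $z'$ gives $t+z'\le l'+r$. So $I''$ has length at most $z'-l'\le r-t<r-m$. ∎

In particular, $\sum_J|J|\le hL$.

### 6.2 Choosing the prime

Call an internal interval $J$ *good* if the following holds at every level $i$ with $\beta^i\ge\kappa g(|J|)$: the parts of $\mathcal P_i$ that come within distance $\beta^i$ of $\alpha(J)$ have distinct residues. Otherwise call it *bad*.

At such a level, the neighborhood in question is covered by $|J|/\beta^i+1=O(1/\varepsilon)$ balls of radius $2\beta^i$. Over all levels, goodness therefore concerns $O(\log^3N)$ pairs of parts.

The difference of two part numbers has at most $\log N$ prime divisors. So $J$ is bad for only $O(\log^4N)$ primes. For large $N$ there are at least $\log^6N$ primes up to $\log^7N$, and $J$ is bad for at most an $\varepsilon$ fraction of them.

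The interval tree does not depend on $p$. By averaging, some prime satisfies
$$\sum_{J\text{ bad}}|J|\le\varepsilon hL.\tag{8}$$
Fix this prime and delete all proper descendants of bad intervals. Every remaining internal interval is good.

### 6.3 Corridors for the intervals

Let $J=[a,b]$ have end ports $A,B$. By (6), $A\subseteq\operatorname{Ball}(\alpha(a),1.5g_a)$, and similarly for $B$. The ports are therefore disjoint by (3) and (7).

Let $a'$ be the last time in $J$ at which $\alpha$ is in $A$, and let $b'$ be the first time in $J$ at which it is in $B$. By (3) and (6),
$$g_a/2\le a'-a\le150g_a,\qquad g_b/2\le b-b'\le150g_b.\tag{9}$$
In particular, $b'-a'\ge2$.

Let $J^\circ$ be the set of integers strictly between $a+g_a/2$ and $b-g_b/2$. For $t\in J^\circ$, put
$$r_J(t)=\kappa\min\{t-a,b-t\},\qquad j_J(t)=\lceil\log_\beta r_J(t)\rceil.$$
Define
$$X_J=\bigcup_{t\in J^\circ}\ \bigcup_{u\in\operatorname{Ball}(\alpha(t),\,r_J(t))}\operatorname{Cyl}_{j_J(t)}(u).\tag{10}$$
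This is a tube around the subpath that narrows toward its ends, enlarged by all vertices with matching residues.

Let $U_J$ be the component of $H[X_J\setminus(A\cup B)]$ that contains $\alpha(a'+1),\dots,\alpha(b'-1)$. It is adjacent to both ports.

**Lemma 10.** Each $(A,U_J,B)$ is a corridor, and the corridors of the children of an internal interval arise from a split. All states on the corridors of any one root-to-leaf path lie in a single list.

**Proof.** The root triple is a corridor, since its port centers are $x_0$ and $y_0$. By Lemma 7, for the first sentence it suffices to verify the splits.

Let $J$ be split at $z$, with new port $Q$ and children $J_1,J_2$. Passing to a child shrinks $J^\circ$ and does not increase $r_J$ or $j_J$. Hence $X_{J_1},X_{J_2}\subseteq X_J$.

We have $r_J(z)>\kappa Mg_z=2g_z$, so $Q\subseteq X_J$. The port $Q$ is connected, is disjoint from $A$ and $B$, and contains $\alpha(z)\in U_J$. Thus $Q\subseteq U_J$.

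*A separation fact.* Suppose $t_1,t_2\in J$ satisfy $\Delta=|t_1-t_2|\ge g_z$, and $d(u_l,\alpha(t_l))\le\kappa\Delta$ for $l=1,2$. Put $i=\lceil\log_\beta(\kappa\Delta)\rceil$. Then
$$d(u_1,u_2)\ge\Delta/100-2\kappa\Delta>\Delta/200=\beta^2\kappa\Delta>\beta^{i+1}.$$
So $u_1,u_2$ lie in different parts of $\mathcal P_i$. Since $J$ is good, their level-$i$ residues differ.

*Disjointness.* Suppose $v\in X_{J_1}\cap X_{J_2}$, with witnesses $(t_1,u_1)$ and $(t_2,u_2)$ in (10). Then $\Delta=t_2-t_1>g_z$, and
$$r_{J_l}(t_l)\le\kappa|t_l-z|\le\kappa\Delta.$$
Both cylinders thus have level at most $i$. So $u_1$ and $u_2$ share the level-$i$ residue of $v$, contradicting the separation fact.

Suppose next that $v\in X_{J_1}\cap B$, with witness $(t_1,u_1)$. Take $t_2=b$ and $u_2=v$. Now $\Delta>Mg_b\ge g_z$, so $d(v,\alpha(b))\le1.5g_b\le\kappa\Delta$. Also $r_{J_1}(t_1)\le\kappa\Delta$, and we get the same contradiction. Symmetrically, $X_{J_2}\cap A=\emptyset$.

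It follows that $U_{J_1}$ is a connected subset of $X_J\setminus(A\cup B)$. It contains $\alpha(a'+1)$, so $U_{J_1}\subseteq U_J$. Likewise $U_{J_2}\subseteq U_J$. These two sets are disjoint from each other and from $Q$, so we have a split.

*Membership in a list.* Fix a root-to-leaf path. Let $v=\alpha(z)$, where $z$ is its last split time. If there is no split, choose any $v$.

The time $z$ lies in the core of every internal interval $J$ on the path, so $v$ lies in the region used at $J$. The port created at $J$ has radius $g=g(|J|)$, and its center is within $|J|+g/2\le3g/\varepsilon$ of $v$. Hence all ports on the path belong to $\operatorname{Ports}(v)$.

Let $v'=\alpha(a'+1)$, with $a'$ taken from the leaf interval. For every $J$ on the path, $v'\in U_J\cap\alpha(J)$. It remains to show that $X_J\in\mathcal X(v')$.

Take $j^*=\lceil\log_\beta|J|\rceil$. Every $u$ in (10) is within $2\beta^{j^*}$ of $v'$. By (7),
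$$\kappa\varepsilon|J|/4<r_J(t)\le\kappa|J|,$$
so the levels in (10) lie between $j^*-O(\log(1/\varepsilon))$ and $j^*$.

The times with $j_J(t)=j$ lie within $\beta^j/\kappa$ of an end of $J$. The corresponding vertices $u$ are therefore covered by $O(1)$ balls of radius $2\beta^j$, and they give $O(1)$ cylinders.

Thus $X_J$ is a union of $O(\log\log N)$ cylinders. For large enough $C_1$, there are at most $k$ of them and all have the form (4). ∎

### 6.4 Cost and demand

**Lemma 11.** For a suitable constant $\varepsilon_0$ and the correct guesses, some tame derivation has cost at most $1.03L$ and demand at least $0.97\lambda L$.

**Proof.** For a leaf $J=[a,b]$, let $\zeta_J$ be the following walk in the inner edge set of its corridor. It follows $T_A$ from $q_a$ to $\alpha(a')$, then $\alpha$ to $\alpha(b')$, and then $T_B$ to $q_b$.

Give the leaf the bit $\sigma=\operatorname{par}(\zeta_J)$. Give each internal interval the sum of its children's bits. Concatenation shows that walks of the required parities exist. Choose the bits $\eta$ from the top down by Lemma 8(b). By Lemmas 9 and 10, this is a tame derivation.

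Let $\gamma_J$ be the reference walk at a leaf $J$, and put $\Gamma=\sum_J\gamma_J$. Each split port belongs to two leaves, so
$$S:=\sum_{\text{leaves }[a,b]}(g_a+g_b)\le2\varepsilon L+2\varepsilon hL\le4\varepsilon hL.$$
We have
$$|\gamma_J|\le|\zeta_J|\le|J|+g_a+g_b\le2|J|.$$
So the derivation costs at most $1.02L+S$.

Next we bound $|\Gamma+\alpha|$. By (9), $\zeta_J$ differs from the subpath $\alpha[a,b]$ in at most $151(g_a+g_b)$ edges. The even set $\gamma_J+\zeta_J$ has at most $4|J|$ edges. There are three kinds of leaves.

- If $J$ is short, then $4|J|<8/\varepsilon<\operatorname{girth}(H)$. So $\gamma_J+\zeta_J=\emptyset$.
- If the core is empty, then $|J|\le2M(g_a+g_b)$.
- The bad leaves have total length at most $\varepsilon hL$, by (8).

Consequently,
$$|\Gamma+\alpha|\le151S+8MS+4\varepsilon hL.$$

By Lemma 9, we can choose $\varepsilon_0$ so that the right side, and hence also $S$, is at most $0.01L$. The cost bound follows. Lemma 8(a), inequality (2) and Lemma 5 give demand
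$$\operatorname{dem}(\Gamma+\pi)\ge\operatorname{dem}(\alpha+\pi)-0.01\lambda L\ge0.97\lambda L.\qquad∎$$

**Proof of Theorem 2.** Try all the polynomially many guesses $(\mu,x_0,y_0,L,p)$. For each, construct the restricted grammar and apply Lemma 4 with budget $1.03L$. Skip guesses whose LP is infeasible.

Since $h=O(\log N)$, equation (5) gives
$$2^h=N^{O(1)},\qquad \Lambda^{\sqrt h}=2^{O(\sqrt{\log N}\,(\log\log N)^3)}=N^{o(1)}.$$
So the running time is polynomial.

For the correct guesses, Lemmas 11 and 8(a) give an even set whose demand-to-size ratio is at least
$$\frac{0.97\lambda}{9\cdot1.03}>\frac{\lambda}{9.6}.$$
Return the best cut found. Including preprocessing, the approximation ratio is at most $9.6\cdot1.01<10$. ∎

## 7. From sparsest cuts to fair decompositions

We return to the original graph.

**Proof of Theorem 3.** We use the ellipsoid method [GLS] with an approximate separation oracle. For $\theta>0$, consider nonnegative capacities $c_e$ and nonnegative demands $w(u,v)$ on the pairs with $t(u,v)>0$, subject to
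$$\sum_e\ell(e)c_e\le\theta,\qquad \sum_{\{u,v\}}t(u,v)w(u,v)=1,\qquad \operatorname{cap}(S)\ge\operatorname{dem}(S)\ \text{ for all }S\subseteq V.\tag{11}$$

Suppose $\theta<\theta^*/10$, and let $(c,w)\ge0$ satisfy the first two constraints. An optimal measure $\nu^*$ gives
$$\sum_S\nu^*_S\operatorname{cap}(S)\le\theta,\qquad \sum_S\nu^*_S\operatorname{dem}(S)\ge\theta^*.$$
Some cut therefore has ratio below $1/10$. Theorem 2 finds one with ratio below 1, which is a violated constraint.

For such $\theta$, the ellipsoid method certifies infeasibility of (11) using polynomially many cuts. Whenever it does so, LP duality gives a cut measure of value greater than $\theta$ supported on those cuts. We find that measure by solving the restricted LP.

Start with $\theta=\min d(u,v)/t(u,v)\ge\theta^*$, where the minimum is over positive targets. Whenever the oracle fails to find a violated constraint, halve $\theta$ and restart. The first successful run has $\theta\ge\theta^*/20$. Singleton cuts show that $\theta^*\ge\min\ell/\max t$, so there are polynomially many runs. ∎

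The next statement does not use (F4).

**Proposition 12.** Let $G$ and $R$ be as in Theorem 1, and let rational targets $t(u,v)\in[0,1]$, not all zero, be given. Suppose that for some $a\ge1$ one of the following holds.

(i) Some cut measure is at most 1 on edges and at least $Rt(u,v)/a$ on all pairs.

(ii) Some random partition of $V$, with arbitrary clusters, cuts each edge with probability at most $a/R$ and separates each pair with probability at least $t(u,v)$.

Then, without knowing $a$, one can sample in polynomial time a partition that satisfies (1), (3) and the upper bound in (2) of Theorem 1, and separates every pair with probability at least $t(u,v)/(80a)$.

**Proof.** Condition (ii) implies (i). Color the clusters by independent fair bits, and multiply the distribution of the resulting cut by $2R/a$.

By Theorem 3, we can therefore compute a cut measure $\nu$ of polynomial support that is at most 1 on edges and satisfies $\nu(u,v)\ge Rt(u,v)/(20a)$. Put $\Delta=\lfloor R/4\rfloor$.

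*Step 1: fairness.* Select each set $S$ independently with probability $\nu_S/(R+\nu_S)$, and delete all edges leaving selected sets. Each edge is deleted with probability at most $1/R$. A pair $u,v$ is disconnected with probability at least
$$1-\prod_{S\text{ separating }u,v}\frac1{1+\nu_S/R}\ \ge\ 1-\frac1{1+\nu(u,v)/R}\ \ge\ \frac{t(u,v)}{40a}.$$

*Step 2: diameter.* Apply (F3) with parameter $\Delta$ in each remaining component. If $\Delta=0$, use singletons. Call the resulting parts *base clusters*. They have induced diameter at most $\Delta$. Each edge has now been cut with probability $O(1/R)$; this is trivial when $R\le3$.

*Step 3: compression.* If $R>D$, output the base clusters. Otherwise fix a shortest path $v_0,\dots,v_D$. Its $i$-th *segment* runs from $v_{i(2\Delta+1)}$ to $v_{i(2\Delta+1)+\Delta}$, for
$$0\le i<m=\Big\lfloor\frac{D-\Delta}{2\Delta+1}\Big\rfloor+1.$$
Since $3\Delta+1\le R\le D$, we have $m\ge2$. Distinct segments are at distance greater than $\Delta$, so each base cluster meets at most one segment.

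Use a fair coin to select either the even-indexed or the odd-indexed segments. For each selected segment, merge all base clusters that meet it.

*Analysis.* A merged cluster is connected and has induced diameter at most $3\Delta\le R$. It contains the ends of its segment, which are at distance $\Delta$. The number of these clusters is always at least
$$\lfloor m/2\rfloor\ge\frac m3\ge\frac{D-\Delta}{3(2\Delta+1)}\ge\frac D{4R}.$$

Given the base clusters, the cluster of $u$ is left unchanged with probability at least $1/2$. So $u,v$ are separated in the output with probability at least $t(u,v)/(80a)$.

Merging cuts no new edges. A union bound along a shortest path gives separation probability $O(\rho_{uv})$. Finally, the number of clusters is at most one plus the number of cut edges in a fixed spanning tree. Its expectation is at most $1+O(n/R)$. ∎

**Proof of Theorem 1.** The case $n=1$ is trivial. Otherwise take $t(u,v)=\min\{1,\rho_{uv}\}$. The measure in (F4) satisfies condition (i) of Proposition 12 with $a=C_0$. The theorem follows with $c=1/(80C_0)$. ∎

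The probabilities in Theorem 1 are optimal up to constants. On a long path, clusters of diameter at most $R$ force some edge to be cut with probability $\Omega(1/R)$, and the lower bound in the theorem matches its upper bound for every pair.
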